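\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Omin}{\OO_{\mathrm{min}}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\area}{\mathrm{Area}}
\newcommand{\voct}{v_{\mathrm{oct}}}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\arctanh}{arctanh}

\begin{document}

\title{Small volume orbifolds with prescribed torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n=4$ and for every $n\geq 7$, this paper determines the unique smallest volume orientable hyperbolic $3$--orbifold whose fundamental group has an element of order $n$. These were the remaining values of $n$. As a consequence, for every finite group $F\subset SO(3)$, we identify the lattice of least co-volume in $PSL(2,\CC)$ that contains $F$.
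\end{abstract}

\maketitle

\section{Introduction}

Siegel's problem asks for the lattices of least co-volume acting on hyperbolic space. In dimension three, the volumes of hyperbolic orbifolds form a well-ordered set \cite{DM}, so there is also a minimizer among the lattices with any prescribed property. One of the simplest things to prescribe is a finite subgroup. This paper solves that version of the problem.

All $3$--orbifolds below are orientable, and hyperbolic ones have finite volume. We do not distinguish an orbifold from its mirror image. We say that $\OO=\HH^3/\Gamma$ \emph{has $n$--torsion} if $\Gamma$ contains an element of order $n$. The smallest orbifold with $n$--torsion is known for four values of $n$, by the following results \cite{GM93,GM09,MM,Meyerhoff}.

\begin{theorem}[Gehring--Marshall--Martin, Meyerhoff]\label{thm:known}
There is a unique smallest hyperbolic $3$--orbifold $\Omin$. Its volume is $0.03905...$, and its group contains $A_5$, so it has $2$--, $3$-- and $5$--torsion.

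The orbifold $\OO_6=\HH^3/PGL(2,\ZZ[e^{2\pi i/3}])$, of volume $0.0845...$, is the unique smallest non-compact orbifold, and the unique smallest orbifold with $6$--torsion.
\end{theorem}

For larger $n$, the natural candidates were constructed by Conder and Martin in 1993 \cite{CM}.

\begin{define}\label{def:prism}
For $n\geq 7$, consider the compact hyperbolic triangular prism whose three sides meet at angles $\pi/2,\pi/3,\pi/n$, whose bottom is perpendicular to all three sides, and whose top is perpendicular to the two sides along the $\pi/n$ edge and meets the third side at angle $\pi/3$. The orbifold $\OO_n$ is the double of this prism.
\end{define}

Gehring and Martin proved lower bounds for the volume in the presence of $n$--torsion, $n\geq 6$ \cite{GM99}, and Martin estimated the co-volume of groups containing a $(2,3,n)$ triangle group \cite{Martin}. For very large $n$, a geometric limit argument and Adams' theorem on limit volumes \cite{Adams} show that a minimizer is a Dehn filling of the Picard orbifold, but this gives no explicit range of $n$. As far as we know, the minimum had not been determined for any specific $n\geq 7$. Our first result determines it for all of them.

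\begin{theorem}\label{thm:high}
Let $n\geq 7$, and let $\OO$ be a hyperbolic $3$--orbifold with $n$--torsion. Then $\vol(\OO)\geq\vol(\OO_n)$, with equality if and only if $\OO=\OO_n$. Furthermore,
\begin{equation}\label{eq:Vn}
\vol(\OO_n)=\frac{\voct}{12}-\frac14\int_0^{2\pi/n}\arccosh\frac{\cos\theta}{2\cos\theta-1}\,d\theta ,
\end{equation}
where $\voct=3.6638...$ is the volume of a regular ideal octahedron.
\end{theorem}

These volumes increase strictly with $n$, from $\vol(\OO_7)=0.1771...$ toward $0.3053...$.

The last and hardest value is $n=4$, because axes of order $4$ can cross one another. Here the minimizer is arithmetic.

\begin{define}\label{def:O4}
Let $\mathbb K$ be the cubic field of discriminant $-44$. The quaternion algebra $(-1,-1)_{\mathbb K}$ is ramified at the real place and at the unique prime over $2$. The Hurwitz quaternions lie in a unique maximal order of this algebra. Its normalizer projects to a lattice in $PSL(2,\CC)$, and $\OO_4$ is the quotient orbifold.
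\end{define}

The Hurwitz units and $1+\mathbf i$ generate a copy of $S_4$ in this lattice. By Borel's formula \cite{Borel}, \cite[Chapter 11]{MR}, the norm one group has co-volume $0.26477...$ and index $4$, so $\vol(\OO_4)=0.06619...$.

\begin{theorem}\label{thm:four}
The orbifold $\OO_4$ is the only hyperbolic $3$--orbifold with $4$--torsion and volume less than $0.0662$.
\end{theorem}

Write $D_n$ for the dihedral group of order $2n$. The group of $\OO_n$ contains $D_n$ for $n=4$ and $n\geq 6$. Thus the three theorems together account for every finite subgroup of $SO(3)$.

\begin{corollary}\label{cor:finite}
Let $F\subset SO(3)$ be finite. Among hyperbolic $3$--orbifolds whose group contains a copy of $F$, there is a unique one of least volume:
\[
\begin{array}{|l|c|c|}\hline
F&\text{minimizer}&\text{volume}\\ \hline
\text{a subgroup of }A_5&\Omin&0.03905...\\
\ZZ_4,\ D_4,\ S_4&\OO_4&0.06619...\\
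\ZZ_6,\ D_6&\OO_6&0.0845...\\
\ZZ_n,\ D_n\ \ (n\geq 7)&\OO_n&\text{given by \eqref{eq:Vn}}\\ \hline
\end{array}
\]
\end{corollary}

In terms of symmetry groups: if a finite group $G$ of orientation-preserving isometries of a hyperbolic $3$--manifold $M$ has a point stabilizer containing $F$, then $\vol(M)/|G|$ is at least the number in the table. Regular manifold covers of the minimizers show that each bound is sharp.

Our method comes from Atkinson and Futer's work on link orbifolds \cite{AF1}, which rests on two operations. The first is to drill out the singular locus, using the collars provided by torsion to control the volume, and then refill it. The second is to lower a torsion label, and study the result using the orbifold theorem and the Schl\"afli formula. In \cite{AF2}, they found the smallest orbifold in which \emph{all} torsion orders are at least $n\geq4$. That hypothesis excludes vertices from the singular locus, whereas we assume nothing beyond the existence of one element. For recent restrictions on the underlying space of a small orbifold, see Futer and Shalen \cite{FS}.

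\subsection*{Organization}
Section \ref{sec:picard} shows that a small orbifold with a wide collar is a Dehn filling of the Picard orbifold, and compares the volumes of those fillings. Section \ref{sec:high} deduces Theorem \ref{thm:high}, with a separate argument for groups that contain the $(2,3,7)$ triangle group.

Section \ref{sec:reduce} treats an edge labeled $4$ that ends at an octahedral vertex, and therefore has no collar. We relabel it $3$. The main new ingredient is a differential inequality for the volume as the cone angle increases, which forces a collapse before the angle passes $116^\circ$. It follows that the relabeled orbifold is spherical. Section \ref{sec:spherical} lists the possibilities, and only two survive. Appendix \ref{sec:long} eliminates one of them, completing the proof of Theorem \ref{thm:four}.

Beyond the cited results, no computer search is involved. The decimals in the paper are published volumes, or values of explicit elementary functions and integrals.

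\section{Filling the Picard orbifold}\label{sec:picard}

In this section we set up the drilling and filling argument. The orbifold that plays the role of surgery parent is the \emph{Picard orbifold} $\PP=\HH^3/PSL(2,\ZZ[i])$, of volume $v_\PP=\voct/12=0.30532...$. A cusp is \emph{non-rigid} if its cross-section is a torus or a pillowcase $S^2(2,2,2,2)$.

\begin{theorem}[Adams \cite{Adams}]\label{thm:adams}
The only hyperbolic $3$--orbifold with a non-rigid cusp and volume less than $0.4444$ is $\PP$.
\end{theorem}

The orbifold $\PP$ has a single cusp, a pillowcase with translation lattice $\ZZ[i]$. For a primitive lattice vector $s$, let $\PP(ns)$ be the Dehn filling along $s$ whose core is labeled $n$.

An \emph{axis of order $n$} for a lattice $\Gamma$ is a line $\alpha\subset\HH^3$ whose pointwise stabilizer has order exactly $n$. Let $x(\alpha)$ be the infimum of $\cosh d(\alpha,g\alpha)$ over all $g\in\Gamma$ with $g\alpha\neq\alpha$. Define a decreasing function
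\[
\Theta(x)=\left(\frac{x^2}{x^2-1}\right)^{3/2}\left(1+\frac{0.91}{x}\right),\qquad x>1 .
\]

\begin{proposition}\label{prop:drill}
Let $\alpha$ be an axis of order $n$ for $\OO=\HH^3/\Gamma$, on which its stabilizer acts cocompactly. If $x(\alpha)\geq x>1$ and $\Theta(x)\,\vol(\OO)<0.4444$, then $\OO=\PP(ns)$ for some $s$.
\end{proposition}

\begin{proof}
The image of $\alpha$ is a circle, or an interval with dihedral endpoints. Removing it leaves a hyperbolic orbifold $\mathcal Q$ with a non-rigid cusp. In a regular manifold cover of $\OO$, the translates of $\alpha$ form a geodesic link with an embedded collar of radius $r$, where $\cosh 2r=x$. By \cite[Proposition 4.3]{AF1}, which combines estimates of Agol--Dunfield \cite{AST} and Przeworski \cite{Prz}, drilling such a link multiplies the volume by at most $\coth^3(2r)(1+0.91/\cosh 2r)=\Theta(x)$. Hence $\vol(\mathcal Q)<0.4444$, and Theorem \ref{thm:adams} gives $\mathcal Q=\PP$.
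\end{proof}

Fillings of $\PP$ were studied numerically by Vesnin, Mednykh, and Zimmermann \cite{VMZ}. We need a comparison that is uniform in $n$.

\begin{proposition}\label{prop:fill}
Let $n=4$ or $n\geq 7$, let $\theta_n=2\pi/n$, and suppose $\PP(ns)$ is hyperbolic.
\begin{enumerate}
\item If $|s|=1$, then $n\geq 7$ and $\PP(ns)=\OO_n$. Its volume is given by \eqref{eq:Vn}, and is at most $v_\PP-\theta_n^2/8$.
\item If $|s|>1$, then $\vol(\PP(ns))\geq v_\PP-0.092\,\theta_n^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Because of the symmetry $z\mapsto iz$, we may assume that $s=1$, or $s=1+i$, or $|s|^2\geq5$.

Suppose $|s|^2\geq 5$. The translates of the horoball of height $1$ have disjoint interiors. So a manifold cover of $\PP(ns)$ is obtained from a manifold cover of $\PP$ by filling slopes of length $\ell=n|s|>2\pi$ on disjoint cusps. Futer, Kalfagianni, and Purcell \cite[Theorem 1.1]{FKP} showed that this multiplies the volume by at least $(1-(2\pi/\ell)^2)^{3/2}$. That factor is at least $1-0.3\,\theta_n^2$, which proves (2) in this case.

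For the two remaining slopes, we deform the cone angle. The level $2$ congruence subgroup of $PSL(2,\ZZ[i])$ is normal and torsion-free, with cusp lattice $2\ZZ[i]$. Pull back the metric of $\PP(ns)$ to the corresponding cover of $\PP$, and complete it. The result is a closed cone manifold, singular along a link, with all cone angles $2\theta_n\leq\pi$. By Kojima's theorems \cite{Kojima}, the angles $2\theta$ can be decreased continuously to $0$, ending at the complete structure, and each structure is determined by its angles. The holonomy is therefore invariant under the deck group up to conjugacy. It extends uniquely to $PSL(2,\ZZ[i])$, and the extension is continuous in $\theta$. In particular, torsion elements keep their orders.

Let $\lambda(\theta)>0$ be the translation length of an element that forms a basis of $\ZZ[i]$ together with $s$. The core of the filling is an interval of length $\lambda/2$, so the Schl\"afli formula \cite[Theorem 3.20]{CHK} gives
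\begin{equation}\label{eq:schlafli}
\vol(\PP(ns))=v_\PP-\frac14\int_0^{\theta_n}\lambda(\theta)\,d\theta .
\end{equation}

To compute $\lambda$, consider $t(z)=z+1$, $u(z)=z+i$, $l(z)=-z$ and $a(z)=-1/z$. The elements $a,l,al$ have order $2$, while $at$ and $ual$ have order $3$. We normalize the deformed holonomy so that $t,u,l$ act as $e^{\xi}z$, $e^{\eta}z$, $1/z$. Since $a$ and $al$ have trace zero, $a$ has matrix $\left(\begin{smallmatrix}p&q\\-q&-p\end{smallmatrix}\right)$ with $q^2-p^2=1$. The order $3$ conditions read $4p^2\sinh^2(\xi/2)=1=-4q^2\sinh^2(\eta/2)$. Eliminating $p$ and $q$ gives
\begin{equation}\label{eq:apoly}
(2\cosh\xi-1)(2\cosh\eta-1)=1 .
\end{equation}

If $s=1$, then $\xi=i\theta$ and $\lambda=|\mathrm{Re}\,\eta|$, where $\cosh\eta=\cos\theta/(2\cos\theta-1)$. At $\theta=\pi/2$ this would give $\lambda=0$, so $n\neq 4$. For $n\geq 7$ we have $\cosh\lambda\geq1/\cos\theta\geq\cosh\theta$, and \eqref{eq:schlafli} yields both the formula and the inequality in (1). To identify the filling, recall that $\PP$ is the double of the pyramid lying above the unit hemisphere, over the square $0\leq\mathrm{Re}\,z,\mathrm{Im}\,z\leq\frac12$. The filling makes the walls $\mathrm{Re}\,z=0$ and $\mathrm{Re}\,z=\frac12$ meet at angle $\pi/n$. This produces the prism of Definition \ref{def:prism}.

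If $s=1+i$, write $\xi=i\theta/2+w$ and $\eta=i\theta/2-w$, so that $\lambda=|\mathrm{Re}\,w|$. With $y=\cosh w$ and $c=\cos(\theta/2)$, equation \eqref{eq:apoly} becomes $y^2-cy+c^2-1=0$. One root lies in $(-1,0)$ and would give $\lambda=0$. Thus
\[
\cosh\lambda=\tfrac12\Big(c+\sqrt{1+3\sin^2(\theta/2)}\Big)\leq 1+\tfrac{3}{16}\theta^2 .
\]
Hence $\lambda\leq\sqrt{3/8}\,\theta$, and \eqref{eq:schlafli} gives $\vol(\PP(ns))\geq v_\PP-0.077\,\theta_n^2$.
\end{proof}

\section{Torsion of order at least $7$}\label{sec:high}

This section proves Theorem \ref{thm:high}. The collars come from the following theorem \cite[Theorem 4.18]{GM94}.

\begin{theorem}[Gehring--Martin]\label{thm:collar}
Let $d$ be the distance between two distinct axes of order $n$ in a lattice. If $n\geq 7$, then
\[
\cosh d\geq x_n:=\frac{1}{2\sin^2(\pi/n)}-1 .
\]
If $n=4$, and the axes do not meet in $\HH^3$ or at infinity, then $\cosh d\geq x_4:=(1+\sqrt3)/2$.
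\end{theorem}

The value $x_7=1.6559...$ is too small for Proposition \ref{prop:drill}, so $n=7$ requires two extra lemmas. The first uses polynomial trace identities of the kind introduced in \cite{GM94}. See \cite{AF2} for a sharper statement, drawn from tables of two-generator groups.

\begin{lemma}\label{lem:gap}
Let $\alpha$ be an axis of order $7$ for a lattice $\Gamma$. Then either $x(\alpha)\geq1.874$, or $\Gamma$ contains a Fuchsian $(2,3,7)$ triangle group.
\end{lemma}

\begin{proof}
Put $b=4\sin^2(\pi/7)=0.75302...$ and $\epsilon=1-b$. Normalize so that $f=\mathrm{diag}(e^{\pi i/7},e^{-\pi i/7})$ rotates about $\alpha$. For $g=\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)\in\Gamma$, let $z(g)=bqr$ and $z'(g)=-bps=-b-z(g)$. If $D$ is the complex distance from $\alpha$ to $g\alpha$, and $d$ is the real distance, then
\[
\cosh D=1+2z(g)/b,\qquad b\cosh d=|z(g)|+|z(g)+b| .
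\]
Matrix multiplication gives
\[
z(gfg^{-1})=z(z+b),\quad z(gfg^{-1}fg)=z(z-\epsilon)^2,\quad z'(gf^{-1}g^{-1}fg)=z'(z'-\epsilon)^2,
\]
where $z=z(g)$ and $z'=z'(g)$.

Let $Z$ be the set of all values $z(g)$ and $z'(g)$ with $g\alpha\neq\alpha$. Elements that preserve $\alpha$ give the values $0$ and $-b$. For $z\in Z$, Theorem \ref{thm:collar} says that $|z|+|z+b|\geq 2-b$, so $|z|\geq\epsilon$. Since $b>\epsilon$, the last two identities show that $|z||z-\epsilon|^2\geq\epsilon$ for all $z\in Z$ other than $\epsilon$.

We claim that $|z|>0.498$ for $z\in Z\smallsetminus\{\epsilon,-1\}$. This set is invariant under $z\mapsto-b-z$, so it suffices to treat the case $\mathrm{Re}\,z\geq-b/2$. Then $|z-\epsilon|^2\leq|z|^2+\epsilon b+\epsilon^2=|z|^2+\epsilon$. Hence $|z|(|z|^2+\epsilon)\geq\epsilon$, which proves the claim.

For such a $z$, the number $z(z+b)$ lies in $Z$, because a rotation of order $7$ about another axis cannot preserve $\alpha$. It differs from $\epsilon$, because the solutions of $z(z+b)=\epsilon$ are $\epsilon$ and $-1$. So $|z||z+b|>0.498$, and $\cosh d\geq2\sqrt{0.498}/b>1.874$.

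Finally, if $z(g)\in\{\epsilon,-1\}$, then $\cosh D=\pm x_7$. In this case $\alpha$ and $g\alpha$ are perpendicular to a common plane, at the same distance as adjacent points of order $7$ for the $(2,3,7)$ triangle group. The rotations about two such points generate a subgroup of index at most $2$ in the triangle group. Since the triangle group is perfect, they generate all of it.
\end{proof}

For the second lemma we use Miyamoto's theorem \cite{Miyamoto}. Let $T_\ell$ be the regular truncated tetrahedron whose truncation triangles are at distance $\ell$ from one another, and let $\mu(\ell)$ be its volume divided by the total area of these four triangles.

\begin{theorem}[Miyamoto]\label{thm:miyamoto}
Let $N$ be a finite-volume hyperbolic $3$--manifold with geodesic boundary, in which every geodesic arc perpendicular to $\partial N$ at both ends has length at least $\ell$. Then $\vol(N)\geq\mu(\ell)\,\area(\partial N)$. The function $\mu$ is strictly increasing, and $\mu(0)=\voct/4\pi$.
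\end{theorem}

Collars and co-volumes in the next situation were already estimated by Martin \cite{Martin}. We give the argument because we need the case of equality.

\begin{lemma}\label{lem:237}
If the group $\Gamma$ of $\OO$ contains a Fuchsian $(2,3,7)$ triangle group $\Delta$, then $\vol(\OO)\geq\vol(\OO_7)$, with equality only if $\OO=\OO_7$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the plane preserved by $\Delta$. Martin \cite{Martin} proved that distinct $\Gamma$--translates of $\Pi$ are disjoint. Let $\ell$ be the least distance between two of them, and let $p\in\Pi$ be the foot of a common perpendicular of length $\ell$. Let $\delta$ be the least distance between points of the orbit $\Delta p$.

Two points of $\Delta p$ at distance $\delta$ lie below two translates of $\Pi$. The right-angled hexagon formula gives $\sinh^2\ell\,\cosh\delta-\cosh^2\ell\geq\cosh\ell$, that is,
\begin{equation}\label{eq:hexagon}
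\cosh\delta\geq\frac{\cosh\ell}{\cosh\ell-1}.
\end{equation}
If $p$ is a point of order $7$, then $\cosh\delta=x_7$. Otherwise its stabilizer has order at most $3$, so $2\pi(\cosh(\delta/2)-1)\leq3\cdot\pi/21$, which forces $\cosh\delta<x_7$. Thus $\ell\geq\ell_7$, where $\cosh\ell_7=x_7/(x_7-1)$.

The tetrahedron $T_{\ell_7}$ has dihedral angles $2\pi/7$, and its mirrors cut it into $24$ copies of the prism defining $\OO_7$. So $\mu(\ell_7)=21\vol(\OO_7)/\pi$. Since $\Delta$ is a maximal Fuchsian group, it is the full stabilizer of each side of $\Pi$. Hence cutting $\OO$ along the image of $\Pi$ produces boundary of area $\pi/21$ if some element of $\Gamma$ exchanges the two sides of $\Pi$, and of area $2\pi/21$ otherwise. Theorem \ref{thm:miyamoto}, applied in a manifold cover, gives $\vol(\OO)\geq\vol(\OO_7)$.

Suppose equality holds. Then $\ell=\ell_7$, and some element exchanges the sides of $\Pi$. The stabilizer of $\Pi$ thus acts on $\Pi$ as the full $(2,3,7)$ reflection group, so $\Gamma$ contains the half-turns about its mirror lines. Also, every common perpendicular of length $\ell$ ends at points of order $7$. Equality in \eqref{eq:hexagon} shows that $\Pi$ and the planes above three mutually adjacent such points truncate a copy of $T_{\ell_7}$. Each truncation triangle is centered at a point of order $3$, so $\Gamma$ contains the rotation group of $T_{\ell_7}$. This group, $\Delta$, and the half-turns generate $\pi_1(\OO_7)$. So $\OO_7$ covers $\OO$, and the degree is $1$.
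\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Formula \eqref{eq:Vn} is part of Proposition \ref{prop:fill}. Suppose that $\OO$ has $n$--torsion and $\vol(\OO)\leq\vol(\OO_n)$. There is an axis $\alpha$ whose order $m$ is a multiple of $n$, and $\vol(\OO)\leq\vol(\OO_m)$. It suffices to prove that $\OO=\OO_m$, since strict monotonicity of \eqref{eq:Vn} then gives $m=n$.

An axis of order $m\geq 7$ cannot end at a cusp, so its stabilizer acts cocompactly on it. If $m=7$, Lemmas \ref{lem:gap} and \ref{lem:237} let us assume that $x(\alpha)\geq1.874$. For $m\geq 8$, we use Theorem \ref{thm:collar} and the bound $\vol(\OO_m)\leq v_\PP-\theta_m^2/8$. This gives the following table.
\[
\begin{array}{|c|c|c|c|c|}\hline
m&x(\alpha)\geq&\Theta\leq&\vol(\OO)\leq&\Theta\cdot\vol(\OO)\leq\\ \hline
7&1.874&2.46&0.178&0.438\\
8&2.414&1.83&0.229&0.420\\
9&3.274&1.49&0.245&0.366\\
\geq10&4.236&1.33&0.306&0.407\\ \hline
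\end{array}
\]
In every row, Proposition \ref{prop:drill} gives $\OO=\PP(ms)$. Since $0.092<1/8$, Proposition \ref{prop:fill} forces $|s|=1$ and $\OO=\OO_m$.
\end{proof}

\section{Reduction from order $4$ to order $3$}\label{sec:reduce}

For the rest of the paper, $\OO$ is a hyperbolic orbifold with $4$--torsion and $\vol(\OO)<0.0662$. The aim of this section is to show that $\OO$ is obtained from a spherical orbifold by changing a single label. We begin by locating the edge whose label will change. A \emph{turnover} is a sphere with three cone points.

\begin{lemma}\label{lem:vertex}
The orbifold $\OO$ is closed, and has a vertex $v$ with labels $(2,3,4)$. Every embedded turnover in $\OO$ is spherical.
\end{lemma}

\begin{proof}
By Theorems \ref{thm:known} and \ref{thm:high}, $\OO$ is closed and all its labels are at most $6$. In particular, there is an axis $\alpha$ of order $4$. If there is no $(2,3,4)$ vertex, then the translates of $\alpha$ are disjoint, and $x(\alpha)\geq x_4$. Since $\Theta(x_4)<5.28$, Proposition \ref{prop:drill} gives $\OO=\PP(4s)$. Proposition \ref{prop:fill} then gives $\vol(\OO)>0.078$, a contradiction.

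An embedded non-spherical turnover is incompressible, so it cannot be Euclidean. A hyperbolic one is isotopic to a totally geodesic turnover, or to the double cover of a totally geodesic mirrored triangle; see \cite[Theorem 2.1]{AS}. As its labels are at most $6$, its area is at least $\pi/10$. Cutting along it and applying Theorem \ref{thm:miyamoto} with $\ell=0$ gives $\vol(\OO)\geq\voct/40>0.09$, another contradiction.
\end{proof}

\begin{define}\label{def:reduced}
Let $e$ be the edge at $v$ labeled $4$. Its other endpoint $w$ is different from $v$. Put $\nu=1$ if $w$ has labels $(2,2,4)$, and $\nu=2$ if $w$ has labels $(2,3,4)$. The \emph{reduced orbifold} $\OO'$ is obtained from $\OO$ by labeling $e$ with $3$.
\end{define}

We connect $\OO$ to $\OO'$ through cone manifolds, using three facts about closed orientable cone $3$--manifolds with cone angles at most $\pi$.
\begin{itemize}
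\item The cone angles are local coordinates on the space of hyperbolic cone structures \cite{Weiss}.
\item The Dirichlet polyhedron about any point, viewed in the cone over the link of that point, is convex \cite[Section 3.2]{BLP}.
\item A sequence with curvatures in $[-1,0]$, bounded diameters, and embedded smooth balls of a fixed radius has a subsequence that converges in the bi-Lipschitz sense to a cone manifold \cite[Section 3.4]{BLP}.
\end{itemize}
By the first fact, $\OO$ begins a family of hyperbolic cone structures $\OO(\theta)$, with angle $\theta$ along $e$ and all other angles unchanged. Let $[\pi/2,\theta^*)$ be the maximal interval of this family, subject to $\theta^*\leq2\pi/3$. Set $\theta_0=116^\circ$.

\begin{proposition}\label{prop:collapse}
We have $\theta^*\leq\theta_0$. Along some sequence $\theta\to\theta^*$, the lengths of all singular edges of $\OO(\theta)$ tend to $0$. The orbifold $\OO'$ is spherical.
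\end{proposition}

The proof takes four lemmas. The first is topological.

\begin{lemma}\label{lem:geometric}
The orbifold $\OO'$ has a metric of constant curvature.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:vertex} and the irreducibility of $\OO$, every embedded sphere that meets the singular locus at most three times bounds a discal suborbifold of $\OO$. After relabeling, it bounds a discal suborbifold of $\OO'$. Any other orientable closed $2$--suborbifold of $\OO'$ with $\chi\geq0$ is a torus or pillowcase, and so misses $e$. It compresses in $\OO$, and the same disk compresses it in $\OO'$. Thus $\OO'$ is irreducible and atoroidal. By the orbifold theorem \cite{BLP,CHK}, it has constant curvature or is Seifert fibered. The local group $A_4$ at $v$ rules out a fibration.
\end{proof}

The link $\Lambda$ of $v$ in $\OO(\theta)$ is the double of a spherical triangle with angles $\pi/2,\pi/3,\theta/2$. Its area is $\theta-\pi/3$. Let $\rho$ be the hypotenuse of this triangle, and $\psi$ the leg opposite the angle $\pi/3$. Then
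\[
\tau:=\cos\rho=\frac{\cot(\theta/2)}{\sqrt3}\geq\frac13,\qquad\cos\psi=\frac1{2\sin(\theta/2)} .
\]

Let $V(\theta)$ be the volume of $\OO(\theta)$, and $L(\theta)$ the length of $e$. The Schl\"afli formula says that $V'=-L/2$. We will compare $V$ with a model solution of this equation. For $\pi/2\leq\theta\leq\theta_0$, define $L_0$ and $W$ by
\[
\cosh L_0(\theta)=\frac{\sin\psi(\theta_0)}{\sin\psi(\theta)},\qquad W(\theta)=\frac12\int_\theta^{\theta_0}L_0 .
\]

\begin{lemma}\label{lem:ode}
We have $\theta^*\leq\theta_0$, and $V\leq\nu W$ on $[\pi/2,\theta^*)$.
\end{lemma}

\begin{proof}
In the hyperbolic cone over $\Lambda$, let $r$ be the distance from the apex and $\sigma$ the angle from the direction of $e$. Let $K(\theta,h)\in[0,\infty]$ be the volume of the region $\tanh r\cos\sigma\leq\tanh h$. This region is cut off by the plane perpendicular to $e$ at distance $h$. We claim that
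\begin{equation}\label{eq:cell}
V/\nu\leq K(\theta,L/\nu).
\end{equation}

Consider a point $x$ reached from $v$ by a minimizing segment with coordinates $(r,\sigma)$. Parametrize $e$ by arclength from $v$, and let $f(t)=\cosh d(x,e(t))$. Since $\OO(\theta)$ has curvature at least $-1$ in the sense of Alexandrov, $f''\leq f$ as a distribution. Also $f(0)=\cosh r$ and $f'(0^+)\leq-\sinh r\cos\sigma$.

If $\nu=1$, every direction at $w$ is within $\pi/2$ of $e$, so $f'(L^-)\geq0$. The function $f'(t)\cosh(L-t)+f(t)\sinh(L-t)$ is non-increasing, hence non-negative at $t=0$. This says that $\tanh r\cos\sigma\leq\tanh L$. If $\nu=2$ and $x$ is at least as close to $v$ as to $w$, then
\[
f(0)\leq f(L)\leq f(0)\cosh L+f'(0^+)\sinh L,
\]
which gives $\tanh r\cos\sigma\leq\tanh(L/2)$. The same holds with $v$ and $w$ exchanged. This proves \eqref{eq:cell}.

When the region defining $K(\theta,h)$ is compact, it is the double of an orthoscheme. Its essential dihedral angles are $\theta/2$ (along an edge of length $h$), $\pi/3$, and $\beta$, where $\cos\beta=\cosh h\sin\psi$. For $h=L_0(\theta)$, the angle $\beta=36.12...^\circ$ is independent of $\theta$. It exceeds $30^\circ$, so the orthoscheme is indeed compact. It shrinks to a point at $\theta_0$, so the Schl\"afli formula gives
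\[
K(\theta,L_0(\theta))=W(\theta).
\]
At $\theta=\pi/2$, we compare it with the Coxeter tetrahedron $[4,3,5]$, which has $\beta=36^\circ$ and whose double has volume $0.07177...$. The two values of $\beta$ differ by less than $0.0023$ radians, and between them the edge with angle $\beta$ is shorter than $0.81$. By the Schl\"afli formula again, $W(\pi/2)>0.069>V(\pi/2)/\nu$.

Wherever $V/\nu\geq W$, inequality \eqref{eq:cell} implies that $L/\nu\geq L_0$, and hence $(V/\nu-W)'\leq0$. Since $V/\nu-W$ starts out negative, it can never become positive. Finally, $V>0$ and $W(\theta_0)=0$, so $\theta^*\leq\theta_0$.
\end{proof}

Next we must prevent the diameter from going to infinity. This requires a fact about the link.

\begin{lemma}\label{lem:link}
The diameter of $\Lambda$ is at most $\rho$.
\end{lemma}

\begin{proof}
Let $p_1,p_2,p_3\in S^2$ be the vertices of the triangle, $h_j$ its altitudes, and $s_j$ the reflection in the side opposite $p_j$. We have $\langle p_j,p_k\rangle\geq\tau$. Both acute angles are at most $\pi/3$, so $\sin^2h_j\leq\frac34\sin^2\rho$, and hence $2\sin^2h_j\leq3(1-\tau)$.

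Let $x=\sum a_jp_j$ and $y=\sum b_jp_j$ be unit vectors in the triangle, so that $\sum a_j\geq1$ and $\sum b_j\geq1$. Choose $j$ to minimize $a_jb_j$. Then
\[
\langle x,y\rangle\geq\tau+3(1-\tau)a_jb_j,\qquad
\langle x,s_jy\rangle=\langle x,y\rangle-2a_jb_j\sin^2h_j\geq\tau .
\]
The union of the triangle and its image under $s_j$ is convex. So $x$ is within distance $\rho$ of both copies of $y$ in $\Lambda$.
\end{proof}

Let $R$ be the greatest distance from $v$ to a point of $\OO(\theta)$, and let $d$ be the inradius of the Dirichlet polyhedron about $v$, measured from its apex. Part (1) below is a quantitative form of the thick vertex lemma of \cite{BLP}.

\begin{lemma}\label{lem:dirichlet}
\begin{enumerate}
\item $\tanh d\geq\tau\tanh R$.
\item $R$ is bounded on $[\pi/2,\theta^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\zeta\in\Lambda$, let $y(\zeta)$ be the hyperbolic cotangent of the radius of the Dirichlet polyhedron in direction $\zeta$. The maximum of $y$ is $\coth d$. Its minimum is $\coth R$, attained at some point $\xi$. Let $\gamma\leq\rho$ be the distance from $\xi$ to $\zeta$. For a dense set of $\zeta$, the segment from $\xi$ to $\zeta$ extends indefinitely without meeting a cone point. Convexity of the polyhedron over this extended segment, read in the Klein model, gives
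\[
y(\zeta)\sin(\gamma+t)\leq\coth R\,\sin t+\coth d\,\sin\gamma\qquad(0\leq t\leq\rho).
\]
By continuity, this holds for all $\zeta$. Taking $y(\zeta)=\coth d$ and letting $t\to0$ gives $\coth d\cos\gamma\leq\coth R$, which implies (1).

Now take $t=\rho-\gamma$ and apply (1). We find that the polyhedron contains the region
\[
\tanh r\leq\frac{\tau\tanh R}{\cos(\rho-\gamma)} .
\]
This bound on $r$ decreases with $\gamma$. By Lemma \ref{lem:link} and the Bishop--Gromov inequality, the disk of radius $\gamma$ about $\xi$ occupies at least the fraction $(1-\cos\gamma)/(1-\tau)$ of $\Lambda$. Hence $V$ is at least $\area(\Lambda)/(2\pi(1-\tau))$ times the volume of the solid in $\HH^3$ defined by the same inequality and $\gamma\leq\rho$.

In the limit $R\to\infty$, this solid is obtained by rotating a right triangle about its hypotenuse. The triangle has one ideal vertex, and its finite side has length $h=\arctanh\tau$. In the upper half-space, with the ideal vertex at $\infty$, the volume of the solid is
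\[
\pi\int_0^{\sinh h}\frac{\sinh h-s}{\cosh^2h-s^2}\,ds=\pi(h\tanh h-\log\cosh h)=\pi\int_0^\tau\arctanh s\,ds\geq\frac{\pi\tau^2}2 .
\]
So if $R$ is unbounded, then $\lim_{\theta\to\theta^*}V\geq\Phi(\theta^*)$, where
\[
\Phi(\theta)=\frac{(\theta-\pi/3)\,\tau^2}{4(1-\tau)} .
\]
The function $\Phi$ is decreasing, because $\tau'/\tau=-1/\sin\theta$ gives $\Phi'/\Phi\leq6/\pi-2<0$. If $\theta^*\leq106^\circ$, then $\Phi(\theta^*)\geq\Phi(106^\circ)>0.067$, whereas $V<0.0662$. If $\theta^*>106^\circ$, then $\Phi(\theta^*)\geq\Phi(116^\circ)>0.049$, whereas Lemma \ref{lem:ode} gives
\[
V\leq2W(106^\circ)\leq\frac{\pi}{18}L_0(106^\circ)<0.047
\]
for $\theta\geq106^\circ$. Either way we have a contradiction, proving (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:collapse}]
The bound on $\theta^*$ is in Lemma \ref{lem:ode}. Suppose that $R$ stays away from $0$ along a sequence $\theta\to\theta^*$. By Lemma \ref{lem:dirichlet}, the diameters are bounded, and there are smooth balls of a fixed radius near $v$. A subsequence then converges to a hyperbolic cone structure with angle $\theta^*$. Local rigidity at this limit extends the family past $\theta^*$, which is impossible. So $R\to0$.

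Rescale the metrics by $1/R$. By Lemma \ref{lem:dirichlet}(1), the compactness theorem applies again. A subsequence converges to a Euclidean cone structure with angle $\theta^*$ along $e$. In particular, the unscaled edge lengths tend to $0$ along this subsequence.

Lift the Euclidean cone metric to the universal cover of $\OO'$. The cone angle is $3\theta^*<2\pi$ over $e$, and the metric is smooth away from the preimage of $\bar e$. This is a non-negatively curved Alexandrov space with a cocompact group of isometries. By the splitting theorem \cite[Chapter 10]{BBI}, it is the product of some $\RR^j$ and a compact space. If $\OO'$ were hyperbolic or Euclidean, the space would be quasi-isometric to $\HH^3$ or $\RR^3$. This forces it to be flat $\RR^3$, which has no singular points. By Lemma \ref{lem:geometric}, $\OO'$ is spherical.
\end{proof}

\section{Spherical orbifolds and $4$--torsion}\label{sec:spherical}

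In this section we identify the pair $(\OO',e)$ and prove Theorem \ref{thm:four}. The spherical orbifolds that arise belong to Dunbar's list of non-fibering examples \cite{Dunbar}. We derive the part of the list that we need directly.

View $S^3$ as the unit quaternions, with $(l,r)\in S^3\times S^3$ acting by $x\mapsto lxr^{-1}$. Let $T^*$ be the binary tetrahedral group of Hurwitz units. The finite subgroups of $S^3$ that contain $T^*$ are $T^*$ itself, its normalizer $O^*$, and two binary icosahedral groups, which are conjugate under $O^*$. Let $\phi$ be the golden ratio. We write $I^*$ for the icosahedral group consisting of $T^*$ and the even permutations of $\frac12(\pm\phi,\pm\phi^{-1},\pm1,0)$. Let $G_0\subset SO(4)$ be the image of $I^*\times O^*$.

The $G_0$--orbit of $1$ is the set $X=I^*O^*$ of $240$ points. Besides $I^*$, it consists of the following vectors, divided by $\sqrt8$, with coordinates in any order:
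\begin{itemize}
\item $(\pm2,\pm2,0,0)$;
\item $(\phi^2,\phi^{-1},\phi^{-1},\phi^{-1})$ and $(\phi,\phi,\phi,\phi^{-2})$, with an even number of sign changes;
\item $(\sqrt5,1,1,1)$, with an odd number of sign changes.
\end{itemize}
Point stabilizers in $G_0$ embed in both $A_5$ and $S_4$. All tetrahedral subgroups of $A_5$ are conjugate, so the points with stabilizer $A_4$ are exactly those of $X$. On the order $3$ axis through $1$ in direction $\mathbf i+\mathbf j+\mathbf k$, the points of $X$ next to $1$ are
\[
p=(\phi^2,\phi^{-1},\phi^{-1},\phi^{-1})/\sqrt8,\qquad p^-=(\sqrt5,-1,-1,-1)/\sqrt8 .
\]
At each of these two distances from $1$ there are four points of $X$, which $A_4$ permutes transitively. So each of the segments $[1,p]$ and $[1,p^-]$ is reversed by an element of $G_0$. Their midpoints $w_1$ and $w_2$ have stabilizer $D_3$. No other interior point does, since a half-turn there would carry an endpoint into the interior. Thus the two edges of $S^3/G_0$ labeled $3$ at the image of $1$ are the \emph{short edge} $e_1=[1,w_1]$ and the \emph{long edge} $e_2=[1,w_2]$.

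\begin{lemma}\label{lem:list}
We have $\OO'=S^3/G_0$, and $e$ is $e_1$ or $e_2$.
\end{lemma}

\begin{proof}
Write $\OO'=S^3/G$, with $v$ the image of $1$. Let $G^*\subset S^3\times S^3$ be the preimage of $G$. We may assume that $G^*$ meets the diagonal in $T^*$. Let $G_1,G_2$ be the projections of $G^*$ to the two factors, and $N_1,N_2$ its intersections with them. Then $G^*$ is the graph of an isomorphism $G_1/N_1\to G_2/N_2$, which matches the two images of each element of $T^*$. A normal subgroup of $G_j$ either contains $T^*$, or is one of $1$, $\{\pm1\}$, $Q_8$. So either both $N_j$ contain $T^*$, or $N_1=N_2$ is one of those three groups.

We use two observations. First, a double cover of $\OO'$ is unbranched over $e$, so it induces a double cover of $\OO$. Second, if the double of a labeled tetrahedron is a closed hyperbolic orbifold, then by Mostow rigidity the tetrahedron is one of the nine compact Coxeter tetrahedra. Their doubles have volume at least $0.0717$, and those with linear diagrams have a label $5$; see \cite{MR}. In particular, $G$ is not the rotation subgroup of a rank $4$ reflection group.

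\smallskip
\emph{Case 1: $N_1=N_2\subset\{\pm1\}$.} If $G_1=G_2$, the induced automorphism of $G_1/\{\pm1\}$ fixes $A_4$ pointwise, and so is the identity. Then $G$ preserves $\{\pm1\}\subset S^3$, and $\OO$ is covered by the suspension of $S^2(2,3,4)$, which is spherical. If $G_1\neq G_2$, both are icosahedral. Then $G$ contains, with index at most $2$, a copy of $A_5$ with no fixed vector. This is the rotation subgroup of $[3,3,3]$. So $\OO$ is covered by the double of a tetrahedron whose diagram is linear with labels in $\{3,4\}$. This is not hyperbolic either.

\smallskip
\emph{Case 2: $N_1=N_2=Q_8$.} Then $G_1=G_2$ is $T^*$ or $O^*$. Every automorphism of $O^*/Q_8\cong S_3$ is inner, so after conjugation $G^*=\{(l,r):l\equiv r\bmod Q_8\}$. Thus $G$ is the rotation subgroup of the reflection group $[3^{1,1,1}]$ or $[3,3,4]$, which we have excluded.

\smallskip
\emph{Case 3: both $N_j$ contain $T^*$.} If $G_1=G_2=O^*$, then $G^*$ contains the diagonal copy of $O^*$, contrary to our normalization. So one of the $G_j$ is tetrahedral or icosahedral. It then equals $N_j$, and hence $G^*=G_1\times G_2$. If both factors are icosahedral, then $G$ is the rotation subgroup of $[3,3,5]$, which is excluded. Up to isometries fixing $1$, we are left with
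\[
T^*\times T^*,\qquad O^*\times T^*,\qquad I^*\times T^*,\qquad I^*\times O^* .
\]
In the first two groups, all stabilizers embed in $A_4$. A vertex on an order $3$ axis through $1$ therefore normalizes $T^*$. The points of $O^*$ on such an axis lie in $T^*$, which is contained in the orbit of $1$. This gives $w=v$, a contradiction.

In the third group, $e$ is the image of $[1,p]$ or $[1,p^-]$, and is invariant under the deck involution of $S^3/G\to S^3/G_0$. Then $\OO$ double covers a hyperbolic orbifold, and $\vol(\OO)>0.078$ by Theorem \ref{thm:known}. Only $I^*\times O^*$ remains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Let $\OO$ have $4$--torsion and volume less than $0.0662$. By Lemma \ref{lem:list} and Proposition \ref{prop:long} below, $\OO$ is obtained from $S^3/G_0$ by labeling the short edge with $4$. By Mostow rigidity, there is at most one such hyperbolic orbifold. The orbifold $\OO_4$ satisfies the hypotheses, so it is the only one.
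\end{proof}

\appendix
\section{Ruling out the long edge}\label{sec:long}

We keep the notation of Sections \ref{sec:reduce} and \ref{sec:spherical}. This appendix supplies the last step in the proof of Theorem \ref{thm:four}.

\begin{proposition}\label{prop:long}
The edge $e$ is not the long edge $e_2$.
\end{proposition}

The plan is to find a relation that holds in the complement of $e_2$. It will keep the short edge from shrinking as long as $\theta\leq116^\circ$.

\begin{lemma}\label{lem:relation}
In the fundamental group of $(S^3/G_0)\smallsetminus\bar e_2$, based near $e_1$, there are an order $3$ rotation $A$ about $e_1$, a half-turn $C$ about the adjacent order $2$ edge at $v$, and a half-turn $P$ in the local group of $w_1$, such that $(PC)^3A$ has order $2$.
\end{lemma}

\begin{proof}
For $j=1,2$, let $\Sigma_j\subset S^3$ be the preimage of $\bar e_j$. Each is a $4$--valent graph with vertex set $X$. At a vertex, the directions of $\Sigma_1$ form a regular tetrahedron, and those of $\Sigma_2$ are their negatives. The group $G_0$ acts simply transitively on the non-backtracking directed paths of length two in $\Sigma_1$.

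Let $C$ be conjugation by $\mathbf i$, and put
\[
q=\tfrac12(\phi,1,0,\phi^{-1}),\qquad r=(1,1,0,0)/\sqrt2 .
\]
Then $1,p,q,r$ is a path in $\Sigma_1$, because consecutive inner products all equal $\phi^2/\sqrt8$. Let $m$ be the midpoint of $[p,q]$, and $d$ the midpoint of $[1,r]$. Let $P\in G_0$ take $(1,p,q)$ to $(p,1,Cp)$, and let $Q\in G_0$ take $(1,p,q)$ to $(r,q,p)$. Each reverses an edge, so each is a half-turn. The element $Q$ exchanges $1$ and $r$. It therefore fixes $[m,d]$ and reverses the axis of $C$, and so $CQ$ is a half-turn fixing $d$.

Let $E$ be the union of the geodesic triangles $(1,p,d)$ and $(p,d,m)$, with the points $1$ and $p$ removed. We check that $E$ misses $\Sigma_2$. Let $c\in[1,d]$ be equidistant from $1$ and $p$. From the list of points of $X$, one reads off the following.
\[
\begin{array}{|l|l|c|c|}\hline
\text{point}&\text{nearest in }X&\text{inner product}&\text{next largest}\\ \hline
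w_1\approx(.981,.111,.111,.111)&1,\ p&.981&.884\\
w_2\approx(.946,-.187,-.187,-.187)&1,\ p^-&.946&.917\\
c\approx(.947,.322,0,0)&1,\ p,\ Cp&.947&.927\\
d\approx(.924,.383,0,0)&p,\ Cp,\ q,\ Cq&.939&.924\\ \hline
\end{array}
\]
By the second row, each closed Voronoi cell of $X$ meets $\Sigma_2$ only in four segments issuing from its center. Voronoi cells are convex, and $m$ is a translate of $w_1$. So the triangle $(1,w_1,c)$ lies in the cell of $1$, and the rest of $E$ lies in the cell of $p$. It remains to examine the directions of $E$ at these two points.

At $1$, they lie within $55^\circ$ of a direction of $\Sigma_1$, while every direction of $\Sigma_2$ is more than $70^\circ$ from it. At $p$, let $\zeta_1,\zeta_d,\zeta_q$ be the unit vectors pointing toward $1,d,q$. The linear function $\langle\,\cdot\,,\zeta_1+\zeta_q\rangle$ equals $2/3$ at $\zeta_1$ and $\zeta_q$, and $0.95...$ at $\zeta_d$. Hence it exceeds $2/3$ on the spherical triangle $(\zeta_1,\zeta_d,\zeta_q)$, except at $\zeta_1$ and $\zeta_q$. On the directions of $\Sigma_2$ it equals $\pm2/3$. So this whole triangle of directions misses $\Sigma_2$. In particular, $E\cap\Sigma_2=\emptyset$.

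Lift $E$ to the universal cover of $S^3\smallsetminus\Sigma_2$, and keep the same names for its points. Lift $C$, $P$, $Q$, and an order $3$ rotation $A$ about $[1,p]$, so that they fix $d$, $w_1$, $[m,d]$, and $w_1$ respectively. Point stabilizers upstairs inject into $G_0$, so $CQ$ still has order $2$.

The element $C$ takes the edge $(1,p)$ to the lift of $(1,Cp)$ that is reached by turning at $1$ through the shortest arc of directions. So $PCP$ takes $(p,1)$ to the lift of $(p,q)$ that is reached through the shortest arc from $\zeta_1$ to $\zeta_q$. Because the triangle $(\zeta_1,\zeta_d,\zeta_q)$ misses $\Sigma_2$, this is the lift that meets $E$. Thus $PCP$ takes $w_1$ to $m$, and conjugates $Q$ to one of the half-turns $PA^j$ at $w_1$. We conclude that $Q=PCA^jPCP$, so $CQ$ is conjugate to $(PC)^3A^j$.

If $A^j$ were trivial, then in $S^3$ we would have $r=Q(1)=PC(q)$. But $\langle1,PCq\rangle=\langle p,Cq\rangle=\sqrt{5/8}$, whereas $\langle1,r\rangle=\sqrt{1/2}$. So $j=\pm1$, and we replace $A$ by $A^j$.
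\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Suppose that $e=e_2$, and consider the holonomy of $\OO(\theta)$. We identify $SL(2,\CC)$ with the unit quaternions with complex coefficients. The axes of $A$ and $C$ meet at an angle $\chi$, the leg of the link triangle at $v$ that is opposite $\theta/2$. Thus $\cos\chi=\frac2{\sqrt3}\cos(\theta/2)$. The axis of $P$ meets that of $A$ perpendicularly, at the far end of $e_1$. Up to signs and conjugacy,
\[
A=\tfrac12\pm\tfrac{\sqrt3}2\,\mathbf k,\qquad C=\sin\chi\,\mathbf i+\cos\chi\,\mathbf k,\qquad P=\cos\omega\,\mathbf i+\sin\omega\,\mathbf j ,
\]
where $\omega\in\CC$ and $|\mathrm{Im}\,\omega|>0$ is the length of $e_1$.

The scalar part of $PC$ is $a=-\sin\chi\cos\omega$, and its $\mathbf k$--coefficient is $-\sin\chi\sin\omega$. Cubing replaces the scalar part by $4a^3-3a$, and multiplies the vector part by $4a^2-1$. Put
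\[
S=4\sin^2\chi=4-\tfrac{16}3\cos^2(\theta/2).
\]
By Lemma \ref{lem:relation}, the scalar part of $(PC)^3A$ vanishes. That is,
\[
\cos\omega\,(S\cos^2\omega-3)=\pm\sqrt3\,\sin\omega\,(S\cos^2\omega-1).
\]
In particular $\cos\omega\neq0$. In terms of $x=\pm\sqrt3\tan\omega-1$, the equation becomes
\[
x^3-3Sx-8=0 .
\]
Since $\omega$ is not real, $x$ is a non-real root. The discriminant of this cubic is $108(S^3-16)$. For $90^\circ\leq\theta\leq116^\circ$ we have $0<S<2.503$, so $S^3<15.7$ and the discriminant is negative on the whole closed interval. The non-real roots therefore stay in a compact subset of $\CC\smallsetminus\RR$. It follows that
\[
e^{-2\,\mathrm{Im}\,\omega}=\left|\frac{1+i\tan\omega}{1-i\tan\omega}\right|
\]
stays away from $1$. So the length of $e_1$ is bounded below on $[\pi/2,\theta^*)$, contradicting Proposition \ref{prop:collapse}.
\end{proof}

\begin{thebibliography}{99}

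\bibitem{Adams} C.~Adams, \emph{Limit volumes of hyperbolic three-orbifolds}, J. Differential Geom. 34 (1991).

\bibitem{AS} C.~Adams and E.~Schoenfeld, \emph{Totally geodesic Seifert surfaces in hyperbolic knot and link complements I}, Geom. Dedicata 116 (2005).

\bibitem{AST} I.~Agol, P.~Storm, and W.~Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N.~Dunfield, J. Amer. Math. Soc. 20 (2007).

\bibitem{AF1} C.~Atkinson and D.~Futer, \emph{Small volume link orbifolds}, Math. Res. Lett. 20 (2013).

\bibitem{AF2} C.~Atkinson and D.~Futer, \emph{The lowest volume 3-orbifolds with high torsion}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{BLP} M.~Boileau, B.~Leeb, and J.~Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005).

\bibitem{Borel} A.~Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).

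\bibitem{BBI} D.~Burago, Yu.~Burago, and S.~Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

\bibitem{CM} M.~Conder and G.~Martin, \emph{Cusps, triangle groups and hyperbolic 3-folds}, J. Austral. Math. Soc. 55 (1993).

\bibitem{CHK} D.~Cooper, C.~Hodgson, and S.~Kerckhoff, \emph{Three-dimensional orbifolds and cone-manifolds}, MSJ Memoirs 5, 2000.

\bibitem{Dunbar} W.~Dunbar, \emph{Nonfibering spherical 3-orbifolds}, Trans. Amer. Math. Soc. 341 (1994).

\bibitem{DM} W.~Dunbar and R.~Meyerhoff, \emph{Volumes of hyperbolic 3-orbifolds}, Indiana Univ. Math. J. 43 (1994).

\bibitem{FKP} D.~Futer, E.~Kalfagianni, and J.~Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. 78 (2008).

\bibitem{FS} D.~Futer and P.~Shalen, \emph{The underlying manifold of a low-volume hyperbolic 3-orbifold}, arXiv:2609.16212.

\bibitem{GM93} F.~Gehring and G.~Martin, \emph{6-torsion and hyperbolic volume}, Proc. Amer. Math. Soc. 117 (1993).

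\bibitem{GM94} F.~Gehring and G.~Martin, \emph{Commutators, collars and the geometry of M\"obius groups}, J. Anal. Math. 63 (1994).

\bibitem{GM99} F.~Gehring and G.~Martin, \emph{The volume of hyperbolic 3-folds with $p$-torsion, $p\geq6$}, Quart. J. Math. Oxford 50 (1999).

\bibitem{GM09} F.~Gehring and G.~Martin, \emph{Minimal co-volume hyperbolic lattices, I: The spherical points of a Kleinian group}, Ann. of Math. 170 (2009).

\bibitem{Kojima} S.~Kojima, \emph{Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. 49 (1998).

\bibitem{MR} C.~Maclachlan and A.~Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.

\bibitem{MM} T.~Marshall and G.~Martin, \emph{Minimal co-volume hyperbolic lattices, II: Simple torsion in a Kleinian group}, Ann. of Math. 176 (2012).

\bibitem{Martin} G.~Martin, \emph{Triangle subgroups of Kleinian groups}, Comment. Math. Helv. 71 (1996).

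\bibitem{Meyerhoff} R.~Meyerhoff, \emph{The cusped hyperbolic 3-orbifold of minimum volume}, Bull. Amer. Math. Soc. 13 (1985).

\bibitem{Miyamoto} Y.~Miyamoto, \emph{Volumes of hyperbolic manifolds with geodesic boundary}, Topology 33 (1994).

\bibitem{Prz} A.~Przeworski, \emph{A universal upper bound on density of tube packings in hyperbolic space}, J. Differential Geom. 72 (2006).

\bibitem{VMZ} A.~Vesnin, A.~Mednykh, and B.~Zimmermann, \emph{Surgeries on small volume hyperbolic 3-orbifolds}, Siberian Math. J. 42 (2001).

\bibitem{Weiss} H.~Weiss, \emph{Local rigidity of 3-dimensional cone-manifolds}, J. Differential Geom. 71 (2005).

\end{thebibliography}

\end{document}
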